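\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\NN}{{\mathbb N}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\D}{\Delta}
\newcommand{\G}{\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\tA}{\widetilde A}
\newcommand{\tg}{\widetilde g}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rd}{rd}

\begin{document}

\title[A Haagerup Inequality for $\tA_n$ Buildings]{A Haagerup Inequality for $\tA_n$ Buildings with Degree Polynomial in the Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a free group, a convolver supported in the ball of radius $R$ has norm at most a constant times $R^{3/2}$ times its $\ell^2$ norm. We estimate the exponent which replaces $3/2$ for a group acting freely on the vertices of an $\tA_{n-1}$ building. It is at most an absolute constant times $n^4$, whereas for cocompact actions it is at least $(n^2-1)/2$. A second argument confines it to the interval $[15/2,17/2]$ for cocompact actions on $\tA_3$ buildings. The upper bounds depend neither on the group nor on the thickness.
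\end{abstract}

\maketitle

\section{Introduction}

Let $\G$ be a discrete group with a length function, and write $\rho(g)f=f*g$ for $g\in\CC\G$ and $f\in\ell^2(\G)$. Haagerup \cite{Haa} showed that on a free group $\|\rho(g)\|\le(m+1)\|g\|_2$ whenever $g$ is supported on words of length $m$. Summing over $m\le R$ gives
\begin{equation}\label{RD}
\|\rho(g)\|\le C R^{s}\|g\|_2\qquad\text{for $g$ supported in the ball of radius $R\ge1$,}
\end{equation}
with $s=3/2$. The existence of some such $s$ is Jolissaint's property (RD) \cite{Jol}. For a word length, the infimum of the admissible $s$ is Nica's degree of rapid decay $\rd(\G)$ \cite{N1}. It equals $3/2$ for every non-elementary hyperbolic group \cite{N2}.

Ramagge, Robertson and Steger \cite{RRS} carried Haagerup's inequality over to groups acting freely on the vertices of $\tA_1\times\tA_1$ and $\tA_2$ buildings. In the $\tA_2$ case their constant for elements of shape $(l,m)$ is
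\[
\tfrac12(l+1)(m+1)(l+m+2)\sqrt{\max(l,m)+1},
\]
which gives \eqref{RD} with $s=9/2$. They conjectured that the square root can be dropped, as radial functions suggest, and that there are inequalities of the same kind for all affine buildings. Boyer and Nguyen \cite{BN} have another approach to the $\tA_2$ case. Lafforgue \cite{Laf} and Chatterji \cite{Cha} treated the corresponding symmetric spaces and products. For $\tA_{n-1}$ buildings with $n\ge4$, Valette \cite{Val}, using \cite{Swi}, proved \eqref{RD} for radial functions. For arbitrary functions on a cocompact lattice, Ma, Tiwari and Yu \cite{MTY} recently obtained the factor $\exp(CR\sqrt{\log\log R/\log R})$ in place of $CR^s$.

Our subject is the size of $s$ as a function of the rank. Throughout, $n\ge2$ and $\D$ is the $\tA_{n-1}$ building over a discretely valued division ring. By Tits' classification, every thick $\tA_{n-1}$ building with $n\geq4$ is of this form \cite[Chapter~10]{Ron}. We do not assume that $\D$ is locally finite. Let $d$ be the graph distance on its vertices.

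\begin{thm}\label{main}
Let $\G$ act on $\D$ by type-rotating automorphisms, with vertex stabilizers of order at most $\kappa$. Fix a vertex $v_0$ and put $|\gamma|=d(v_0,\gamma v_0)$. If $R\ge1$ is an integer, $g\in\CC\G$ is supported on $\{|\gamma|\le R\}$ and $f\in\ell^2(\G)$, then
\[
\|f*g\|_2\le\sqrt\kappa\;p(R)\,\|f\|_2\,\|g\|_2
\]
for each of the following choices of $p$:
\begin{enumerate}
\item[(a)] $p(R)=(2nR)^{cn^4}$, where $c$ is an absolute constant;
\item[(b)] $p(R)=C_nR^{\,2^{n-1}+(n-3)/2}$, where $C_n$ depends only on $n$.
\end{enumerate}
\end{thm}

In particular $\G$ has property (RD), but the point of the theorem is the exponent. For cocompact actions radial functions force $s\ge(n^2-1)/2$; see Section~\ref{cocompact}. So by (a) the optimal exponent grows polynomially with the rank, and is at most a constant times the square of the radial one. We obtain $c=10^6$ and have not tried to reduce it. Part (b) is the better bound in small rank. For $n=2,3,4$ its exponents are $3/2$, $4$, $17/2$, against the lower bounds $3/2$, $4$, $15/2$.

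We expect that $(n^2-1)/2$ is always the true exponent, which would be the natural extension to balls of the conjecture in \cite{RRS}. We have not proved this for any $n\ge4$.

Both proofs look for paths which determine a vertex of $\D$, exactly or approximately. That such paths obey an improved norm estimate is an idea found in \cite[Lemma~2.2]{MTY}. The exponent is governed by their length. In Section~\ref{small} paths of length $2^{n-2}$ determine a vertex exactly. In Section~\ref{general} a variational argument shows that length $O(n^3)$ suffices to determine one up to half the original scale.

\subsection{Nonnegative kernels}\label{kernels}

The operator $\rho(g)$ has kernel $T(x,y)=g(x^{-1}y)$, and $\|g^{*k}\|_2\le\|T\|^{k-1}\|g\|_2$. Replacing $g(\gamma)$ by $|g(\gamma)|+|g(\gamma^{-1})|$ does not decrease $\|T\|$ and at most doubles $\|g\|_2$. We may therefore work with $g$ nonnegative and \textbf{symmetric}, meaning $g(\gamma^{-1})=g(\gamma)$.

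A \textbf{path} of length $k$ is any sequence $P=(x_0,\dots,x_k)$, and its weight is $T(P)=\prod_iT(x_{i-1},x_i)$. The next statement is the Perron--Frobenius theorem, applied to a large finite submatrix and restricted to the support of the eigenvector.

\begin{lem}\label{perron}
Let $T\ne0$ be a bounded, symmetric, nonnegative kernel and let $\eps>0$. There are a finite set $F$, a number $\lambda_0\ge e^{-\eps}\|T\|$ and a strictly positive unit vector $w\in\ell^2(F)$ such that $\sum_{y\in F}T(x,y)w(y)=\lambda_0w(x)$ for $x\in F$.
\end{lem}

The \textbf{associated chain} is the Markov chain on $F$ with transition probabilities $T(x,y)w(y)/\lambda_0w(x)$. It is reversible with respect to $\pi=w^2$. We write $\PP_x,\EE_x$ for the chain started at $x$, and $\PP,\EE$ for the chain started from $\pi$. Thus
\begin{equation}\label{pathlaw}
\PP(P)=\lambda_0^{-k}\,w(x_0)T(P)w(x_k).
\end{equation}

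\subsection{Lattices}

Let $K$ be the division ring, $\cO$ its valuation ring and $\varpi$ a uniformizer. Let $V$ be a left $K$-vector space of dimension $n$. A \textbf{lattice} is the $\cO$-span of a basis. For lattices $L\subset L'$ the \textbf{index} $[L':L]$ is the length of $L'/L$. Fix an integer valued function $\vol$ on lattices such that $[L':L]=\vol L'-\vol L$, and put
\[
\delta(L,L')=[L:L\cap L']+[L':L\cap L'].
\]
The vertices of $\D$ are the classes $[L]=\{\varpi^iL\mid i\in\ZZ\}$. The type of $[L]$ is $\vol L$ modulo $n$. Distinct vertices are adjacent if they have representatives with $L\subset L'\subset\varpi^{-1}L$. An automorphism is \textbf{type-rotating} if it adds a constant to all types.

Let $G\le\G\times\ZZ$ consist of the pairs $(\gamma,i)$ such that $\gamma$ adds $i$ to types. Let $(\gamma,i)$ send $L$ to the lattice of volume $\vol L+i$ in the class $\gamma[L]$. One has $L\subset L'$ with index one exactly when the two classes are adjacent and $\vol L'=\vol L+1$. Hence $G$ preserves inclusions, and so also sums, intersections, indices and $\delta$. Lattice stabilizers in $G$ have order at most $\kappa$.

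\begin{lem}\label{lift}
Let $g\in\CC\G$ be nonnegative, symmetric and supported on $\{|\gamma|\le R\}$, and let $v_0=[L_0]$. There is a nonnegative symmetric $\tg\in\CC G$, supported on $\{x\mid\delta(L_0,xL_0)\le nR\}$, whose sum over the fibre above each $\gamma$ is $g(\gamma)$. It satisfies $\|\tg\|_2\le\|g\|_2$ and $\|\rho(\tg)\|\ge\|\rho(g)\|$.
\end{lem}

\begin{proof}
An edge path of length at most $R$ from $v_0$ to $\gamma v_0$ lifts to an increasing chain of lattices, starting at $L_0$, of total index at most $nR$. So $\gamma$ has a lift $x$ with $\delta(L_0,xL_0)\le nR$. For each $\gamma$, place mass $g(\gamma)/2$ at $x$ and at $x^{-1}$. Only the last assertion now needs proof. Given a nonnegative $f\in\CC\G$, let $f_N(\gamma,i)=N^{-1/2}f(\gamma)$ for $0\le i<nN$, and $f_N=0$ elsewhere on $G$. Then $\|f_N\|_2=\|f\|_2$, and $\langle f_N*\tg,f_N\rangle\to\langle f*g,f\rangle$ as $N\to\infty$.
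\end{proof}

\subsection{Halving the radius}

For real $R\ge0$, let $C(R)$ be the supremum of $\|\rho(g)\|/\|g\|_2$ over all lattices $L_0$ and all nonzero $g\in\CC G$ supported on $\{x\mid\delta(L_0,xL_0)\le R\}$. Section~\ref{general} is devoted to the following statement.

\begin{thm}\label{halving}
With $c=10^6$, we have $C(R)\le2^{cn^4-1}\,C(R/2)$ for every $R\ge1$.
\end{thm}

\subsection*{Proof of Theorem~\ref{main}(a)}
If $R<1$ then $C(R)\le\sqrt\kappa$, since the functions concerned are supported on at most $\kappa$ elements. For $R\geq 1$ it takes at least one and at most $\log_2(2nR)$ halvings to bring $nR$ below $1$. So Theorem~\ref{halving} gives $2C(nR)\le\sqrt\kappa\,(2nR)^{cn^4}$. Now symmetrize $g$ and apply Lemma~\ref{lift}. \qed

\subsection{Moving towards a boundary point}

Fix a complete flag $0=V_0\subset V_1\subset\dots\subset V_n=V$, and define
\[
\Phi_jL=L+\varpi^{-1}(L\cap V_j)\qquad(0\le j\le n).
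\]
Each lattice $L$ has a basis $e_1,\dots,e_n$ with $e_j\in V_j$, and $\Phi_j$ multiplies the first $j$ of these vectors by $\varpi^{-1}$. So the $\Phi_j$ commute. For $a\in\NN^n$, where $0\in\NN$, put $\Phi^a=\Phi_1^{a_1}\cdots\Phi_n^{a_n}$ and $|a|=\sum a_j$. The lattices $\Phi^aL$ are distinct, and
\[
[\Phi^aL:L]=\textstyle\sum_j ja_j.
\]
Their classes fill the sector based at $[L]$ which points to the flag.

\begin{lem}\label{merge}
For any lattices $L,L'$ there are $a,a'\in\NN^n$ with $|a|,|a'|\le\delta(L,L')$ and $\Phi^aL=\Phi^{a'}L'$.
\end{lem}

\begin{proof}
Suppose first that $L\subset L'$ has index one. Let $j$ be least with $L\cap V_j\ne L'\cap V_j$. Then $L'=L+\cO u$ with $\varpi u\in L\cap V_j$, so that
\[
\Phi_{j-1}L'=L'+\varpi^{-1}(L\cap V_{j-1})\subset\Phi_jL.
\]
Both sides contain $L$ with index $j$, so they are equal. In general, join $L$ to $L'$ through $L\cap L'$ by $\delta(L,L')$ steps of index one and use commutativity.
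\end{proof}

\section{The General Case}\label{general}

\subsection*{Proof of Theorem~\ref{halving}}
Let $g\ne0$ be nonnegative, symmetric and supported on $\{x\in G\mid\delta(L_0,xL_0)\le R\}$. Let $T$ be its kernel, and put
\[
\Lambda=\|T\|,\qquad\beta=1/R,\qquad L_x=xL_0.
\]
The \textbf{hull} of a path $P=(x_0,\dots,x_k)$ in $G$ is the lattice $H(P)=\sum_iL_{x_i}$. We begin with a version of \cite[Lemma~2.2]{MTY} in which the path determines its label only approximately.

\begin{lem}\label{label}
Let $M$ be a lattice and $k\geq1$. Let $\cP$ be the set of paths of length $k$ whose hull is contained in $M$ with index at most $R/4$. For every finitely supported nonnegative unit vector $w$,
\[
\sum_{P\in\cP}w(x_0)T(P)w(x_k)\le C(R/2)\,\Lambda^{k-1}\|g\|_2.
\]
\end{lem}

\begin{proof}
Let $\Omega=\{h\in G\mid\delta(M,hM)\le R/2\}$. Consider a path $P_0$ from $1$ to $y$. If $aP_0$ and $bP_0$ both lie in $\cP$, then $a^{-1}M$ and $b^{-1}M$ both contain $H(P_0)$ with index at most $R/4$, whence $ba^{-1}\in\Omega$. Therefore
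\[
\Big(\sum_{a:\,aP_0\in\cP}w(a)w(ay)\Big)^2\le\psi(y)^2:=\sum_{h\in\Omega}\sum_{a\in G}w(a)w(ay)w(ha)w(hay).
\]
Summing over $P_0$, we bound the sum in the statement by
\[
\sum_yg^{*k}(y)\psi(y)\le\Lambda^{k-1}\|g\|_2\|\psi\|_2.
\]
Put $\phi(h)=\sum_aw(a)w(ha)$ for $h\in\Omega$, and $\phi=0$ elsewhere. Then
\[
\|\psi\|_2^2=\|\phi\|_2^2=\sum_{x,y}w(x^{-1})\phi(x^{-1}y)w(y^{-1})\le\|\rho(\phi)\|\le C(R/2)\|\phi\|_2,
\]
so that $\|\psi\|_2\le C(R/2)$.
\end{proof}

It remains to find $M$, $w$ and a small $k$ for which this sum is large.

\subsection{Choice of the lattice $M$}

For a lattice $M$, let $\chi_M(x)=e^{-\beta[M:L_x]/2}$ if $L_x\subset M$, and $\chi_M(x)=0$ otherwise. Define
\[
T_M(x,y)=\chi_M(x)T(x,y)\chi_M(y),\qquad\lambda=\sup_M\|T_M\|.
\]
Let $\mu$ be a finitely supported symmetric probability measure on the pairs $(x,y)$ with $T(x,y)>0$. Denote its marginal by $\pi$ and its expectation by $\EE$. As in the Donsker--Varadhan formula for a principal eigenvalue, put
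\[
I(\mu)=\EE\log\frac{\sqrt{\pi(x)\pi(y)}\;T(x,y)}{\mu(x,y)}.
\]
If $Q\ge0$ is positive on the support of $\mu$, Jensen's inequality gives
\begin{equation}\label{jensen}
I(\mu)+\EE\log Q(x,y)\le\log\sum_{x,y}\sqrt{\pi(x)\pi(y)}\;T(x,y)Q(x,y).
\end{equation}
In particular $I(\mu)\le\log\Lambda$.

\begin{lem}\label{round}
Let lattices $N(x),N'(x)\supset L_x$ be given for $x$ in the support of $\pi$, and put $u=\beta\,\EE\,\delta(N(x),N'(y))$. Then
\[
\log\lambda\ge I(\mu)-\frac\beta2\,\EE\big([N(x):L_x]+[N'(y):L_y]\big)-n(u+2\sqrt u).
\]
\end{lem}

\begin{proof}
Fix $\eta>0$. For each lattice $L$, define a probability measure $q_L$ on lattices by $q_L(\Phi^aL)=(1-e^{-\eta})^ne^{-\eta|a|}$. Let
\[
f_M(x)=\sqrt{\pi(x)\,q_{N(x)}(M)},\qquad f'_M(y)=\sqrt{\pi(y)\,q_{N'(y)}(M)}.
\]
Since $\sum_M\|f_M\|_2^2=\sum_M\|f'_M\|_2^2=1$, we have $\sum_M\langle T_Mf_M,f'_M\rangle\le\lambda$. The left side is the sum in \eqref{jensen} for
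\[
Q(x,y)=\sum_M\sqrt{q_{N(x)}(M)\,q_{N'(y)}(M)}\;\chi_M(x)\chi_M(y).
\]
Write $\delta=\delta(N(x),N'(y))$, and choose $a,a'$ for these two lattices by Lemma~\ref{merge}. Retain only the terms $M=\Phi^{a+b}N(x)=\Phi^{a'+b}N'(y)$ with $b\in\NN^n$. Such an $M$ contains each of the two lattices with index at most $n\delta+\sum jb_j$. Summing the geometric series, we get
\[
Q(x,y)\ge e^{-\beta([N(x):L_x]+[N'(y):L_y])/2}\,e^{-(\eta+\beta n)\delta}\prod_{j=1}^n\frac{1-e^{-\eta}}{1-e^{-\eta-\beta j}}.
\]
As $(1-e^{-t})/t$ is decreasing, the $j$th factor of the product is at least $\eta/(\eta+\beta j)\ge e^{-\beta j/\eta}$. So \eqref{jensen} yields the assertion with $nu+\eta u/\beta+\beta n^2/\eta$ as its last term. The infimum of this over $\eta$ is $n(u+2\sqrt u)$.
\end{proof}

Apply this first to the law $\mu$ of one step of a chain associated with $T$, taking $N(x)=N'(x)=L_x$. Here $I(\mu)=\log\lambda_0$ is as close to $\log\Lambda$ as we please, and $u\le1$. Thus
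\begin{equation}\label{local}
\lambda\ge e^{-3n}\Lambda.
\end{equation}
This is an explicit form of operator norm localization in the sense of \cite{CTWY}; compare \cite[Lemma~2.1]{MTY}.

Now set
\[
J_0=10^4n^2,\qquad A=2nJ_0,\qquad\eps=1/A.
\]
Choose $M$, and then $F,w,\lambda_0$ for the kernel $T_M$ as in Lemma~\ref{perron}, so that $\lambda_0\ge e^{-\eps}\lambda$. These stay fixed for the rest of the section, and $(x,y)$ denotes a step of the associated chain. All the $L_x$ with $x\in F$ lie in $M$, and the law $\mu$ of $(x,y)$ satisfies
\[
I(\mu)=\log\lambda_0+\beta\,\EE[M:L_x].
\]
From $I(\mu)\le\log\Lambda$ and \eqref{local} we obtain
\begin{equation}\label{start}
\beta\,\EE[M:L_x]\le3n+\eps\le4n.
\end{equation}
If $N(x)$ and $N'(x)$ lie between $L_x$ and $M$ for all $x\in F$, Lemma~\ref{round} becomes
\begin{equation}\label{FK}
\frac\beta2\,\EE\big([M:N(x)]+[M:N'(y)]\big)\le\eps+n(u+2\sqrt u).
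\end{equation}
In words, a family of lattices which changes slowly along the chain must be close to $M$.

\subsection{Growing the lattices $L_x$}

For $x\in F$ put $N_0(x)=L_x$. Given $N_j$, let $N_{j+1}(x)$ be a lattice $N$ which minimizes
\begin{equation}\label{minimize}
\vol N+A\,\EE_x[N_j(y):N_j(y)\cap N]\qquad\text{subject to }N_j(x)\subset N\subset M.
\end{equation}
The expression takes finitely many values, so a minimizer exists.

\begin{lem}\label{escape}
Let $W\subset M$ be a lattice with $N_J(x)\not\subset W$. Then
\[
\PP_x\big(L_{x_l}\not\subset W\text{ for some }0\le l\le J\big)\ge A^{-J}.
\]
\end{lem}

\begin{proof}
This is clear for $J=0$. Suppose that $N=N_{j+1}(x)\not\subset W$. If already $N_j(x)\not\subset W$, the inductive hypothesis applies. Otherwise $N\cap W$ competes in \eqref{minimize}. Passing from $N$ to $N\cap W$ lowers the volume by $i=[N:N\cap W]>0$. It raises the index inside the expectation by $[N_j(y)\cap N:N_j(y)\cap N\cap W]$, which is at most $i$, and is zero if $N_j(y)\subset W$. Minimality therefore gives $\PP_x(N_j(y)\not\subset W)\ge1/A$. Apply the inductive hypothesis at $y$.
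\end{proof}

\begin{lem}\label{deficit}
If $1\le J\le A/2$, then $\EE[M:N_J(x)]\le72n^2R/J$.
\end{lem}

\begin{proof}
Put $z_j=\beta\,\EE[M:N_j(x)]/n$ and $u_j=\beta\,\EE\,\delta(N_{j+1}(x),N_j(y))$. The $z_j$ are nonincreasing, and $z_0\le4$ by \eqref{start}. Comparing $N_{j+1}(x)$ with the competitor $M$ shows that
\[
\EE_x[N_j(y):N_j(y)\cap N_{j+1}(x)]\le[M:N_{j+1}(x)]/A.
\]
Since $\delta(N,N')=\vol N-\vol N'+2[N':N\cap N']$ and the chain is stationary,
\begin{equation}\label{uj}
u_j\le n(z_j-z_{j+1})+2nz_j/A.
\end{equation}

Suppose, contrary to the assertion, that $z_J>72n/J$. Then $z_j>144n/A>\eps$ for all $j\le J$. For $j<J$, inequality \eqref{FK} gives $z_j+z_{j+1}\le\eps+2u_j+4\sqrt{u_j}$, and hence $z_j\le2u_j+4\sqrt{u_j}$. It follows that $u_j\ge z_j^2/36$: for $u_j\le1$ because $z_j\le6\sqrt{u_j}$, and for $u_j>1$ because $z_j\le4$. The last term in \eqref{uj} is at most $z_j^2/72$, so
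\[
z_j-z_{j+1}\ge\frac{z_j^2}{72n}\ge\frac{z_jz_{j+1}}{72n}.
\]
Thus $1/z_{j+1}-1/z_j\ge1/72n$ for all $j<J$. This gives $z_J\le72n/J$, a contradiction.
\end{proof}

\subsection{Paths with large hull}

For the integers $i\ge0$ with $8^i\le n$, put
\[
J_i=4^iJ_0,\qquad D_i=2^{-i}R/32,\qquad\eps_i=A^{-J_i}.
\]
Note that $J_i\le A/2$. The next lemma allows Lemma~\ref{escape} to be used repeatedly along a single path.

\begin{lem}\label{return}
There is a set $B\subset F$ with $\pi(B)\ge1/4$ and the following property. For every $i$, every $x\in B$ and every lattice $W\subset M$ with $[M:W]\ge D_i$,
\[
\PP_x\big(L_{x_l}\not\subset W\text{ for some }l\le J_i,\text{ and }x_{2J_i}\in B\big)\ge A^{-4J_i}.
\]
\end{lem}

\begin{proof}
Begin with $B=\{x\mid[M:N_{J_i}(x)]<D_i\text{ for all }i\}$. By Lemma~\ref{deficit} and Markov's inequality, the $i$th condition fails on a set of measure at most $2^{-i}/4$. So $\pi(B)\ge1/2$. Begin also with $Y_i=F$ for each $i$. Make deletions of the following two kinds, one at a time, until none is possible:
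\begin{itemize}
\item delete $y$ from $Y_i$ if $\PP_y(x_{J_i}\in B)<\eps_i^2$;
\item delete $x$ from $B$ if $\PP_x(x_{J_i}\notin Y_i)>\eps_i/2$ for some $i$.
\end{itemize}
Let $B_i$ be the set of points deleted from $B$ on account of $i$. Consider the event that $x_0\in B_i$ and that $x_{J_i}$ was deleted from $Y_i$ before $x_0$ was deleted from $B$. By the second rule its probability is at least $\pi(B_i)\eps_i/2$. By the first rule and reversibility it is at most $\eps_i^2$. Hence $\sum\pi(B_i)\le2\sum\eps_i\le1/4$, and the final set $B$ has $\pi(B)\ge1/4$.

Let $x$ belong to the final $B$. Then $N_{J_i}(x)\not\subset W$, by comparison of indices. By Lemma~\ref{escape}, with probability at least $\eps_i/2$ we have both $L_{x_l}\not\subset W$ for some $l\le J_i$ and $x_{J_i}\in Y_i$. Given this, $x_{2J_i}\in B$ with probability at least $\eps_i^2$. Finally, $\eps_i^3/2\ge\eps_i^4$.
\end{proof}

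For $1\le m\le n$ let $i(m)$ be the largest $i$ with $8^im\le n$. The integers $m$ with $i(m)=i$ lie in $(8^{-i-1}n,8^{-i}n]$. There are at most $8^{-i}n$ of them, and their reciprocals add up to at most $1+\log8<4$. Consequently
\begin{equation}\label{sums}
k:=\sum_{m=1}^n2J_{i(m)}\le4nJ_0,\qquad\sum_{m=1}^n\frac{D_{i(m)}}m\le\frac R4.
\end{equation}

\begin{lem}\label{span}
A path $P$ of length $k$ of the stationary chain satisfies $[M:H(P)]\le R/4$ with probability at least $A^{-2k}/4$.
\end{lem}

\begin{proof}
Require $x_0\in B$, and divide the path into stages $m=n,n-1,\dots,1$ of lengths $2J_{i(m)}$. Suppose that at the start of stage $m$ the chain is in $B$, and that $n-m$ linearly independent vectors have been selected from the hull of the path so far. Let $U$ be their $K$-span and $H$ their $\cO$-span. Put
\[
t=\lceil D_{i(m)}/m\rceil,\qquad W=(M\cap U)+\varpi^tM.
\]
The module $\overline M=M/(M\cap U)$ is free of rank $m$, so $[M:W]=mt\ge D_{i(m)}$. By Lemma~\ref{return} and the Markov property, with conditional probability at least $A^{-4J_{i(m)}}$ the stage ends in $B$ and visits a point $x$ for which $L_x$ contains a vector $\xi\notin W$. Select such a vector by some fixed rule.

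The image of $\xi$ in $\overline M$ is not in $\varpi^t\overline M$. So $\xi\notin U$, and
\[
[M\cap(U+K\xi):H+\cO\xi]\le[M\cap U:H]+t-1\le[M\cap U:H]+D_{i(m)}/m.
\]
If all $n$ stages succeed, the selected vectors span a lattice inside $H(P)$ whose index in $M$ is at most $R/4$, by \eqref{sums}.
\end{proof}

We have $T_M\le T$ entrywise, and $\lambda_0\ge e^{-4n}\Lambda$ by \eqref{local}. Combining \eqref{pathlaw} with Lemmas~\ref{span} and~\ref{label} gives
\[
\tfrac14A^{-2k}e^{-4nk}\Lambda^k\le C(R/2)\,\Lambda^{k-1}\|g\|_2.
\]
Here $A^2\le e^{12n}$ and $k\le4\cdot10^4n^3$. Allowing a factor $2$ for the symmetrization of $g$, we conclude that
\[
C(R)\le8\exp(6.4\cdot10^5n^4)\,C(R/2)\le2^{10^6n^4-1}\,C(R/2).
\]
Theorem~\ref{halving} is proved. \qed

\section{The Case of Small Rank}\label{small}

\subsection*{Proof of Theorem~\ref{main}(b)}
Let $g\in\CC\G$ be nonzero, nonnegative, symmetric and supported on $\{|\gamma|\le R\}$. In this section $T$ is its kernel on $\G$. Put $\Lambda=\|T\|$ and $S=(6n+5)nR$.

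We first localize. Let $\widetilde T$ be the kernel of the lift $\tg$ of Lemma~\ref{lift}. By \eqref{local}, with $\beta=1/nR$, there is a lattice $M$ with $\|\widetilde T_M\|\ge\frac34e^{-3n}\|\widetilde T\|$. Outside the set of those $x$ for which $xL_0\subset M$ has index at most $S$, we have $\chi_M\le e^{-3n-5/2}$. As $2e^{-5/2}<1/4$, that set supports a finitely supported nonnegative unit vector $\widetilde w$ with $\langle\widetilde T\widetilde w,\widetilde w\rangle\ge\frac12e^{-3n}\Lambda$.

Let $w(\gamma)$ be the $\ell^2$ norm of $\widetilde w$ on the fibre above $\gamma$. The Cauchy--Schwarz inequality gives $\langle Tw,w\rangle\ge\langle\widetilde T\widetilde w,\widetilde w\rangle$. If $F\subset\G$ is the support of $w$, then the restriction $T_1$ of $T$ to $F\times F$ satisfies
\begin{equation}\label{T1}
\|T_1\|\ge\tfrac12e^{-3n}\Lambda.
\end{equation}

For $x\in F$ the vertex $xv_0$ has a representative between $\varpi^SM$ and $M$. We now write $L_x$ for the representative of $xv_0$ which has the same image as $M$ in $V/V_{n-1}$. Then
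\begin{equation}\label{box}
\varpi^SM\subset L_x\subset\varpi^{-S}M.
\end{equation}
For a path $P$ in $F$, let $H_j(P)$ be the image of $\sum_iL_{x_i}$ in $V/V_{n-j}$. Thus $H_1(P)=M_1$ is independent of $P$. Put $Z=128(2S+1)$.

\begin{lem}\label{doubling}
For $2\le j\le n$ there are lattices $M_j$ in $V/V_{n-j}$ with the following property. Let $\cP_j$ be the set of paths in $F$ of length $2^{j-2}$ with $H_j(P)=M_j$, and let $T_j(x,y)$ be the total weight of those which go from $x$ to $y$. Then
\[
\|T_2\|\ge\|T_1\|/Z,\qquad\|T_{j+1}\|\ge\|T_j\|^2/Z\quad(2\le j<n).
\]
\end{lem}

\begin{proof}
Suppose that $M_j$ has been chosen. Call a lattice $N$ in $V/V_{n-j-1}$ an \textbf{extension} if its image in $V/V_{n-j}$ is $M_j$. Let $E_0$ be the intersection of the image of $M$ with the line $V_{n-j}/V_{n-j-1}$, and let $E_b=\varpi^{-b}E_0$. The \textbf{level} of $N$ is the integer $b$ such that $N$ meets this line in $E_b$. A sum of extensions is an extension. If $N$ has level at most $b$, then $N+E_b$ is the only extension of level $b$ which contains $N$. By \eqref{box}, we need only consider levels in $[-S,S]$.

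Let $w$ be a nonnegative unit eigenvector of the symmetric matrix $T_j$ for the eigenvalue $\|T_j\|$. At each point $x$ of its support we shall declare at most $16(2S+1)$ extensions to be \textbf{heavy}. Let $w_N$ be the restriction of $w$ to the points at which $N$ is heavy, and let $U_N$ be the matrix $T_{j+1}$ which results from the choice $M_{j+1}=N$. Then
\begin{equation}\label{list}
\sum_N\langle U_Nw_N,w_N\rangle\le16(2S+1)\max_N\|U_N\|.
\end{equation}

If $j=1$, call $N$ heavy at $x$ if it contains the image of $L_x$. There is at most one such $N$ of each level. For every path $(x,y)$, the extension $H_2(x,y)$ is heavy at both ends. So the left side of \eqref{list} is at least $\|T_1\|$, as required.

Let $j\ge2$. Choose $x$ with probability $w(x)^2$. Given $x$, choose $P\in\cP_j$ starting at $x$ with probability $T(P)w(y)/\|T_j\|w(x)$, where $y$ is the end of $P$. The reversed path $\overline P$ has the same law as $P$. Write $H=H_{j+1}$, and call $N$ heavy at $x$ if $\PP_x(H(P)\subset N)\ge1/16$. Distinct extensions of one level give disjoint events, so at most $16$ of them are heavy.

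Let $e(P)$ be the least level of an extension which contains $H(P)$ and is heavy at the start of $P$. It exists, because the sum of all the $H(P)$ has level at most $S$. The extension $H(P)+E_b$ is then heavy there whenever $e(P)\le b\le S$. By symmetry, $e(P)\ge e(\overline P)$ with probability at least $1/2$.

Now choose $P$ and $P'$ independently, given their common start $x$. By the Cauchy--Schwarz inequality, both $e(P)\ge e(\overline P)$ and $e(P')\ge e(\overline{P'})$ hold with probability at least $1/4$. Let $b$ be the level of $N=H(P)+H(P')$. If $b<e(P)$, then $H(P')$ lies in $H(P)+E_{e(P)-1}$, which is not heavy at $x$. So this has probability at most $1/16$, and the same holds for $b<e(P')$. Hence, with probability at least $1/8$, the extension $N$ is heavy at both ends of the concatenated path $\overline PP'$.

If those ends are $y$ and $y'$, the path $\overline PP'$ is chosen with probability $\|T_j\|^{-2}w(y)T(\overline PP')w(y')$. So the left side of \eqref{list} is at least $\|T_j\|^2/8$, and a maximizing $N$ serves as $M_{j+1}$.
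\end{proof}

Let $k=2^{n-2}$. The lemma gives
\begin{equation}\label{Tn}
\|T_n\|\ge Z^{1-2k}\|T_1\|^k.
\end{equation}
For an upper bound, fix a path $P_0=(y_0,\dots,y_k)$ in $\G$ with $y_0=1$, and count the $a\in\G$ with $aP_0\in\cP_n$. For such an $a$, Nakayama's lemma shows that $M_n$ is the sum of $n$ of the lattices $L_{ay_i}$, repetitions being allowed. Their volumes differ by at most $2nS$, by \eqref{box}.

Apply a lift of $a^{-1}$ to $G$. We find that $a^{-1}[M_n]$ is the class of a sum of representatives of $n$ of the vertices $y_iv_0$, again with volumes differing by at most $2nS$. The first representative may be fixed by scaling, and there remain at most $4S+1$ choices for each of the others. So the number of elements $a$ is at most $m=\kappa(k+1)^n(4S+1)^{n-1}$.

It follows that $\sum_aT_n(a,ay)\le m\,g^{*k}(y)$ for every $y$. Also $T_n(a,ay)\le g^{*k}(y)$. Therefore
\[
\|T_n\|^2\le\|T_n\|_{HS}^2\le m\,\|g^{*k}\|_2^2\le m\,\Lambda^{2k-2}\|g\|_2^2.
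\]
Together with \eqref{T1} and \eqref{Tn} this gives
\[
\Lambda\le(2e^{3n})^kZ^{2k-1}\sqrt m\,\|g\|_2\le C_n\sqrt\kappa\,R^{\,2k-1+(n-1)/2}\|g\|_2.
\]
Since $2k-1+(n-1)/2=2^{n-1}+(n-3)/2$, Theorem~\ref{main}(b) follows. \qed

\section{Cocompact Actions}\label{cocompact}

\subsection{The degree of rapid decay in type $\tA_{n-1}$}

Suppose that $\D$ is locally finite, with residue field of order $q$. We recall its spherical Plancherel theorem \cite{Mac,Car}. Let $\Theta$ be the torus of those $z\in\CC^n$ with $|z_i|=1$ and $\prod z_i=1$. The radial operators of finite range on the vertices of $\D$ form an algebra which is isomorphic, by a map $X_\varphi\leftrightarrow\varphi$, to the algebra of symmetric polynomials on $\Theta$. One has $\|X_\varphi\|=\max_\Theta|\varphi|$, and every row of $X_\varphi$ has squared $\ell^2$ norm
\[
c_{n,q}\int_\Theta|\varphi(z)|^2\prod_{i<j}\frac{|z_i-z_j|^2}{|z_i-q^{-1}z_j|^2}\,dz.
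\]
For a partition $\alpha=(\alpha_1\ge\dots\ge\alpha_n=0)$, the Schur polynomial $s_\alpha$ corresponds to an operator of range at most $\alpha_1$.

\begin{cor}\label{degree}
If $\G$ acts properly and cocompactly by automorphisms on the locally finite building $\D$, then
\[
\frac{n^2-1}2\le\rd(\G)\le\min\Big(cn^4,\ 2^{n-1}+\frac{n-3}2\Big).
\]
In particular $15/2\le\rd(\G)\le17/2$ if $\D$ has type $\tA_3$.
\end{cor}

\begin{proof}
The type-rotating elements form a subgroup of index at most two, and passing to it does not change $\rd$ \cite{N1}. Vertex stabilizers have bounded order, and $|\gamma|$ is quasi-isometric to word length. So Theorem~\ref{main} gives the upper bound.

The lower bound is the usual radial computation. Let $\varphi=\sum_{\alpha_1\le R}s_\alpha(1)s_\alpha$ and $\Sigma=\sum_{\alpha_1\le R}s_\alpha(1)^2$. Weyl's dimension formula gives $\Sigma\asymp R^{n^2-1}$. We have $\|X_\varphi\|\ge\varphi(1)=\Sigma$. The Plancherel measure is bounded by a multiple of the Weyl measure, for which the $s_\alpha$ are orthonormal. So the rows of $X_\varphi$ have norm $O(\sqrt\Sigma)$.

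Let $v_1,\dots,v_r$ represent the vertex orbits, and put $g_{ij}(\gamma)=X_\varphi(v_i,\gamma v_j)$. These functions are supported on $\{|\gamma|\le R+O(1)\}$, have $\ell^2$ norm $O(\sqrt\Sigma)$, and satisfy $\|X_\varphi\|\le\sum_{i,j}\|\rho(g_{ij})\|$. For one of them, $\|\rho(g_{ij})\|/\|g_{ij}\|_2$ is therefore at least a constant times $\sqrt\Sigma\asymp R^{(n^2-1)/2}$.
\end{proof}

\subsection{Lattices of other types}

Theorem~\ref{main} does not require cocompactness, so it can be applied through a linear representation.

\begin{cor}
There is an absolute constant $c'$ with the following property. If $\mathbf G$ is an absolutely almost simple group over a non-archimedean local field $K_0$, and $\G$ is a cocompact lattice in $\mathbf G(K_0)$, then
\[
\rd(\G)\le c'(\dim\mathbf G)^2.
\]
\end{cor}

\begin{proof}
Over a finite extension $K$ which splits $\mathbf G$, there is a homomorphism $\mathbf G\to\mathrm{PGL}_n$ with finite kernel and $n^2\le248\dim\mathbf G$. Indeed, one may take the natural projective representation in the classical types and the adjoint representation in the exceptional ones. The resulting map $\mathbf G(K_0)\to\mathrm{PGL}_n(K)$ is proper. So $\G$ acts on the $\tA_{n-1}$ building over $K$ by type-rotating automorphisms, with finite vertex stabilizers.

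The group $\G$ also acts properly and cocompactly on the Bruhat--Tits building of $\mathbf G$. Hence it is finitely generated, and its finite subgroups have bounded order. As $|\gamma|$ is at most a constant times word length, Theorem~\ref{main}(a) gives $\rd(\G)\le cn^4\le248^2c\,(\dim\mathbf G)^2$.
\end{proof}

\end{document}
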